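\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{\z@}{1ex}{-\fontdimen2\font}{\bfseries}}
\makeatother

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
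\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{\mathrm{M}}_{g,n}}
\newcommand{\GLp}{\mathrm{GL}_2^+\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}_2\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Bounding polynomials on affine invariant manifolds]{Bounding Polynomials on Affine Invariant Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Filip's theorem that affine invariant manifolds are algebraic and defined over $\Qbar$.
It rests on a maximum principle for polynomials restricted to a $\GLp$-invariant set, and it uses no variations of Hodge structure.
Filip's theorems on real multiplication and torsion are then recovered from the classical theorem of the fixed part.
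\end{abstract}

\maketitle

\section{Introduction}

A flat surface is a compact Riemann surface $X$ together with a nonzero holomorphic $1$-form $\omega$.
Fixing the orders $\kappa=(\kappa_1,\dots,\kappa_n)$ of the zeros of $\omega$ gives a stratum $\cH(\kappa)$, which has two structures.
It is a quasi-projective variety, and it has linear charts given by the periods of $\omega$.
The group $\GLp$ acts on the stratum through its action on the periods, viewed as vectors in $\bR^2$.

Eskin and Mirzakhani \cite{EM} and Eskin, Mirzakhani and Mohammadi \cite{EMM} proved that the orbit closures of this action are \emph{affine invariant manifolds}, that is, they are cut out locally by real linear equations in the periods.
Since periods are transcendental functions, this description does not say how an orbit closure sits with respect to the algebraic structure.
That question was answered by Filip \cite[Theorem 1.1]{Filip}, and our purpose is to give a simpler proof of his result (see Theorems \ref{thm:overC} and \ref{thm:overQbar}).

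\begin{theorem}[Filip]
\label{thm:main}
Every affine invariant manifold is a closed algebraic subvariety of its stratum, and this subvariety is defined over $\Qbar$.
\end{theorem}

Several cases were known before \cite{Filip}.
For closed orbits, algebraicity is due to Smillie (see \cite{SW}) and the field of definition to McMullen \cite{McM_rigid}; see also M\"oller \cite{Mol_VHS}.
In genus $2$, algebraicity is a consequence of McMullen's classification \cite{McM_g2}.
Starting from algebraicity, M\"oller showed that closed orbits satisfy real multiplication and torsion conditions \cite{Mol_VHS,Mol_torsion}.

Filip's argument runs in the opposite direction.
He first establishes real multiplication and torsion on any affine invariant manifold, and then shows that these algebraic conditions define it.
The usual global theorems of Hodge theory require an algebraic base, so he has to prove dynamical substitutes for them.
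This takes the companion paper \cite{ssimple} in the pure case, and an analysis of modified Hodge norms in the mixed case.
It also uses the decomposition of the monodromy obtained in \cite{AEM,Wright}.
To our knowledge this has been the only proof of Theorem \ref{thm:main}; expositions are in \cite{Wright_notes,Filip_survey}.

We do not look for equations.
Instead we bound the dimension of the Zariski closure, by means of an estimate for polynomials.
Marking the zeros of $\omega$ maps the stratum to the Deligne--Mumford compactification $\Mbar$, which we embed in some $\bP^N$.
A homogeneous polynomial $P$ of degree $m$ has a pointwise norm $\norm{P}([z])=|P(z)|/|z|^m$ on $\bP^N$, and we pull this function back to $\bP\cH(\kappa)=\cH(\kappa)/\bC^\times$.

\begin{theorem}
\label{thm:estimate}
There are a compact set $K\subset\bP\cH(\kappa)$ and a locally bounded function $R:\bP\cH(\kappa)\to[1,\infty)$ with the following property.
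For every $\GLp$-invariant subset $Z\subseteq\cH(\kappa)$, every homogeneous polynomial $P$ of degree $m\geq1$ and every $x\in\bP Z$,
\[
\norm{P}(x)\leq R(x)^m\sup_{K\cap\bP Z}\norm{P}.
\]
\end{theorem}

Thus, for polynomials, a closed invariant set behaves as if it were compact.
Siegel's counting argument, which proves Chow's theorem from the Schwarz lemma, now gives algebraicity over $\bC$.
The field of definition comes from a rigidity argument: closed Teichm\"uller geodesics prevent the variety from moving in a family of Galois conjugates.

\begin{remark}[\textbf{What is quoted}]
Besides standard algebraic geometry, the proof of Theorem \ref{thm:main} quotes two results from dynamics, both stated in \S\ref{subsec:dynamics}.
One is the recurrence inequality of Eskin and Masur, which concerns only the ambient stratum.
The other is the density of closed geodesics together with the simplicity of their extreme eigenvalues, and it is needed only for the field of definition.
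Both already underlie the original proof, through \cite{EMM} and \cite{Wright}.
No result of \cite{Filip} or \cite{ssimple} is used.
\end{remark}

\begin{remark}[\textbf{Sources of the ideas}]
\leavevmode
\begin{itemize}
\item[(i)] The counting argument is due to Siegel \cite{Siegel}, and was adapted to noncompact spaces by Andreotti and Grauert \cite{AG}; see also Bost \cite{Bost}.
For analytic subsets of $\bC^N$, Sadullaev \cite{Sadullaev} showed that an estimate of the shape in Theorem \ref{thm:estimate} characterizes pieces of algebraic sets.
Our contribution is the observation that recurrence supplies such an estimate.
\item[(ii)] Subharmonic functions along Teichm\"uller disks are also the basic tool of \cite{ssimple,Filip}, where they arise from Hodge norms.
\item[(iii)] Deducing a field of definition from rigidity is a standard device, used for closed orbits in \cite{McM_rigid}.
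Spanning the tangent space by eigenvectors of closed geodesics is an idea of Wright \cite[\S4]{Wright}.
\end{itemize}
\end{remark}

\paragraph{Outline of the paper.}
Section \ref{sec:background} fixes notation and states the quoted results.
Section \ref{sec:estimate} proves Theorem \ref{thm:estimate}.
Section \ref{sec:algebraicity} deduces Theorem \ref{thm:main}.
Its last subsection, which the main proof does not need, recovers real multiplication and torsion.

\paragraph{Orbifolds.}
We assume $g\geq2$, since in genus one the stratum is a single orbit.
From now on $\cH$ is the finite cover of $\cH(\kappa)$ obtained by labeling the zeros and adding a level $3$ structure.
The covering map is finite, equivariant and defined over $\Qbar$, so it is enough to prove both theorems in $\cH$.

\section{Background on strata}
\label{sec:background}

This section collects the definitions and the known facts that enter the proof.

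\subsection{Definitions}

The space $\cH$ is a smooth quasi-projective variety over $\Qbar$, and it carries a universal curve.
Scaling the $1$-form makes it a $\bC^\times$-bundle over a variety $\bP\cH$.
We write $\bP Z$ for the image in $\bP\cH$ of a set $Z\subseteq\cH$, and we identify functions on $\bP\cH$ with $\bC^\times$-invariant functions on $\cH$.
Let $\Sigma$ denote the labeled set of zeros of $\omega$.
The coarse space $\Mbar$ is projective \cite{Knudsen}, and we have a morphism
\[
\pi:\cH\to\Mbar\subset\bP^N,\qquad (X,\omega)\mapsto(X,\Sigma).
\]
A $1$-form is determined up to scale by its divisor, so each fiber of $\pi$ consists of finitely many $\bC^\times$-orbits.

Near any point, the class $[\omega]\in H^1(X,\Sigma;\bC)$ gives a holomorphic chart on $\cH$, called a period chart.
The following is the definition of \cite[Definitions 1.1, 1.2]{EMM}; see \cite{SY} for a careful discussion of it.

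\begin{definition}
\label{def:affine}
An \emph{affine invariant manifold} of dimension $d+1$ is a closed $\GLp$-invariant set $\cM\subseteq\cH$ such that:
\begin{itemize}
\item[(i)] in a period chart around each of its points, $\cM$ is a finite union of $(d+1)$-dimensional complex linear subspaces defined over $\bR$, called sheets;
\item[(ii)] the unit area locus of $\cM$ is the support of an ergodic $\SL$-invariant probability measure, induced by Lebesgue measures on the sheets.
\end{itemize}
\end{definition}

Self-intersections are allowed.
The smooth locus $\cM^\circ$ consists of the points that lie on only one sheet.
It is open and dense in $\cM$, and it is $\GLp$-invariant.

\subsection{Two facts from dynamics}
\label{subsec:dynamics}

Let $g_t=\operatorname{diag}(e^t,e^{-t})$, let $r_\theta$ be the rotation by $\theta$, and define the circle average
\[
A_tf(x)=\frac1{2\pi}\int_0^{2\pi}f(g_tr_\theta x)\,d\theta .
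\]
The first fact is due to Eskin and Masur \cite[Lemma 7.5]{EMas}.
In the form below it is \cite[Lemma 2.10]{Athreya}, and also the case of the empty manifold in \cite[Proposition 2.13]{EMM}.

\begin{theorem}
\label{thm:recurrence}
There are $t,b>0$ and a locally bounded Borel function $u:\bP\cH\to[1,\infty)$, whose sublevel sets are relatively compact, such that
\[
A_tu\leq\tfrac12u+b.
\]
\end{theorem}

Call $x\in\cH$ \emph{periodic} if $g_Tx=x$ for some $T>0$.

\begin{theorem}
\label{thm:periodic}
\leavevmode
\begin{itemize}
\item[(i)] Periodic points are dense in every affine invariant manifold.
\item[(ii)] Suppose $g_T$ fixes $(X,\omega)$, with $T>0$.
Then the monodromy of $H^1(X,\Sigma;\bC)$ around this closed orbit has $e^T$ and $e^{-T}$ as eigenvalues of algebraic multiplicity one.
The two eigenlines are those of $[\Re\omega]$ and $[\Im\omega]$.
\end{itemize}
\end{theorem}

Both parts can be found in \cite[\S4]{Wright}.
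Part (i) follows from the ergodic theorem and the closing lemma of Hamenst\"adt and of Eskin, Mirzakhani and Rafi \cite{EMR}.
Part (ii) is the Perron--Frobenius property of pseudo-Anosov maps.

\subsection{Two facts from algebraic geometry}
\label{subsec:AG}

\paragraph{Covectors on the space of stable curves.}
Let $\varpi:\cC\to\Delta$ be the Kuranishi family of a stable $n$-pointed curve, with marked sections $\Sigma$ and relative dualizing sheaf $\cK$.
The base $\Delta$ is smooth, and its quotient by a finite group is an open subset of $\Mbar$.
The Kodaira--Spencer map and Serre duality give an isomorphism
\begin{equation}
\label{eq:cotangent}
\Omega^1_\Delta\cong\varpi_*\bigl(\Omega^1_{\cC/\Delta}\otimes\cK(\Sigma)\bigr),
\end{equation}
see \cite[Chapters XI, XIII]{ACG}.
At a smooth fiber this is the familiar description of covectors as quadratic differentials $q$ with at most simple poles on $\Sigma$.
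With a suitable normalization, the value of $q$ on the tangent vector given by a Beltrami differential $\mu$ is $\int q\mu$.

\paragraph{The flat connection is algebraic.}
The bundle $H^1_{rel}$ over $\cH$ with fibers $H^1(X,\Sigma;\bC)$ is the first relative hypercohomology of the complex $\cO(-\Sigma)\to\Omega^1$ on the universal curve.
Hence this bundle, its Gauss--Manin connection $\nabla$ and its section $\omega$ are all algebraic and defined over $\Qbar$; see \cite{KO} and \cite[\S2.2]{Mol_linear}.
The map $v\mapsto\nabla_v\omega$ is the derivative of the period charts, so it is an isomorphism $T\cH\to H^1_{rel}$.
We conclude that the connection on $T\cH$ which is trivial in period charts is algebraic and defined over $\Qbar$.

\section{Polynomials on invariant sets}
\label{sec:estimate}

In this section we prove Theorem \ref{thm:estimate}.
Affine invariant manifolds play no role in it.

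\subsection{Setup}

Fix $t$, $b$ and $u$ as in Theorem \ref{thm:recurrence}.
For $x=(X,\omega)\in\cH$ and $\zeta$ in the unit disk $\bD$, let $x_\zeta$ be the image of $x$ under the element $z\mapsto z+\zeta\bar z$ of $\GLp$.
Its $1$-form is $\omega+\zeta\bar\omega$, whose periods are holomorphic in $\zeta$.
We obtain a holomorphic map
\[
f_x:\bD\to\bP^N,\qquad f_x(\zeta)=\pi(x_\zeta),
\]
the Teichm\"uller disk through $x$.
We will use two identities.
First, the $1$-form of $(x_\xi)_\zeta$ is $(1+\bar\xi\zeta)\omega+(\zeta+\xi)\bar\omega$, so
\begin{equation}
\label{eq:mobius}
f_{x_\xi}(\zeta)=f_x\Bigl(\frac{\zeta+\xi}{1+\bar\xi\zeta}\Bigr).
\end{equation}
Second, $g_tr_\theta$ is the map $z\mapsto e^{i\theta}\cosh t\,(z+re^{-2i\theta}\bar z)$, where $r=\tanh t$.
So for a function $\varphi$ on $\bP\cH$ we have
\begin{equation}
\label{eq:circle}
A_t\varphi(x)=\frac1{2\pi}\int_0^{2\pi}\varphi(x_{re^{i\theta}})\,d\theta.
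\end{equation}

Tangent vectors to $\bP^N$ are measured in the Fubini--Study metric.
We normalize it so that $\norm{f'}^2=\partial_\zeta\partial_{\bar\zeta}\log|F|^2$ when $F$ is a holomorphic lift of $f$ to $\bC^{N+1}\setminus\{0\}$.

The argument has three steps.
Step 1 bounds the derivatives of the maps $f_x$, uniformly in $x$.
Step 2 deduces that averaging lowers $\frac1m\log\norm{P}$ by at most a constant.
Step 3 offsets this loss against the decrease of $u$ outside a compact set.

\subsection{Proof of Step 1}

We claim that there is $C>0$ such that
\begin{equation}
\label{eq:speed}
\norm{f_x'(\zeta)}\leq\frac{C}{1-|\zeta|^2}\qquad\text{for all }x\in\cH,\ \zeta\in\bD.
\end{equation}
By \eqref{eq:mobius} it suffices to treat $\zeta=0$.
The claim then says that the Teichm\"uller metric dominates a multiple of the Fubini--Study metric.
This is well known (compare \cite{Masur}), and here is the computation.

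Take a Kuranishi family $\cC\to\Delta$, with coordinates $s_j$ on $\Delta$, and let $q_j$ correspond to $ds_j$ under \eqref{eq:cotangent}.
Near a node of the central fiber, the family has the form $zw=\tau(s)$ with $|z|,|w|<1$.
There $\Omega^1_{\cC/\Delta}$ is generated by $dz$ and $dw$, while $\cK$ is generated by $dz/z=-dw/w$.
Hence
\[
q_j=\alpha\,\frac{dz^2}{z}+\beta\,\frac{dw^2}{w}
\]
with holomorphic functions $\alpha,\beta$, which are bounded if the chart is small enough.
Near any other point of the central fiber, marked or not, $q_j=\alpha\,dz^2/z$ for a coordinate $|z|<1$ along the fibers and a bounded $\alpha$.
After shrinking $\Delta$, finitely many such charts cover $\cC$.
Within a chart, $z$ and $w$ are each injective on every smooth fiber, and $1/|z|$ is integrable on the unit disk.
Therefore the integrals $\int|q_j|$ over the smooth fibers are uniformly bounded.

Suppose that $(X,\Sigma)$ is one of these fibers.
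Near $\zeta=0$ the map $f_x$ lifts to a curve $s(\zeta)$ in $\Delta$.
The complex structure of $x_\zeta$ has Beltrami differential $\zeta\bar\omega/\omega$, so
\[
|s_j'(0)|=\Bigl|\int_Xq_j\,\frac{\bar\omega}{\omega}\Bigr|\leq\int_X|q_j|.
\]
After shrinking $\Delta$ once more, the holomorphic map $\Delta\to\bP^N$ has bounded derivative.
Thus $\norm{f_x'(0)}$ is bounded for all $x$ with $\pi(x)$ in the image of $\Delta$.
Finitely many such images cover the compact space $\Mbar$, which proves \eqref{eq:speed}.

\subsection{Proof of Step 2}

Let $P$ be a homogeneous polynomial of degree $m\geq1$ and put
\[
\varphi=\frac1m\log\norm{P}:\bP\cH\to[-\infty,\infty).
\]
This function is bounded above, since $\bP^N$ is compact.
Set $a=C^2/(1-r^2)^2$, which does not depend on $P$.
We claim that
\begin{equation}
\label{eq:submean}
\varphi\leq A_t\varphi+a.
\end{equation}
Indeed, lift $f_x$ to a holomorphic map $F:\bD\to\bC^{N+1}\setminus\{0\}$ and write
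\[
\varphi(x_\zeta)+a|\zeta|^2=\frac1m\log|P(F(\zeta))|+\bigl(a|\zeta|^2-\log|F(\zeta)|\bigr).
\]
The first term on the right is subharmonic or identically $-\infty$.
Applying $\partial_\zeta\partial_{\bar\zeta}$ to the second term gives $a-\frac12\norm{f_x'}^2$, which by \eqref{eq:speed} is positive near the closed disk $|\zeta|\leq r$.
So the left side is at most its mean over $|\zeta|=r$ at the point $\zeta=0$.
By \eqref{eq:circle} this reads $\varphi(x)\leq A_t\varphi(x)+ar^2$, and \eqref{eq:submean} follows.

\subsection{Proof of Step 3}

Let $K$ be the closure of $\{u\leq2b+4\}$ in $\bP\cH$.
It is compact, and outside $K$ we have $A_tu\leq\frac12u+b\leq u-2$.
Combining this with \eqref{eq:submean}, the function $\Phi=\varphi-au$ satisfies
\begin{equation}
\label{eq:drift}
\Phi\leq A_t\Phi-a\qquad\text{outside }K.
\end{equation}

Now let $Z$ be an invariant set.
If $\norm{P}$ vanishes on $Z$ there is nothing to prove.
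Otherwise $M=\sup_{\bP Z}\Phi$ is finite.
Invariance gives $A_t\Phi\leq M$ on $\bP Z$, so \eqref{eq:drift} shows that $\Phi\leq M-a$ on $\bP Z\setminus K$.
The supremum can therefore only be approached inside $K$, and for every $x\in\bP Z$ we get
\[
\varphi(x)-au(x)\leq M=\sup_{K\cap\bP Z}\Phi\leq\sup_{K\cap\bP Z}\varphi.
\]
Multiplying by $m$ and exponentiating proves Theorem \ref{thm:estimate}, with $R=e^{au}$.
\qed

\section{Algebraicity and its consequences}
\label{sec:algebraicity}

Throughout this section $\cM\subseteq\cH$ is an affine invariant manifold of dimension $d+1$.
We show first that it is algebraic over $\bC$, and then that it descends to $\Qbar$.

\subsection{Counting polynomials}

\begin{theorem}
\label{thm:overC}
The set $\cM$ is Zariski closed in $\cH$.
\end{theorem}

\begin{proof}
Write $B_\rho\subset\bC^d$ for the open ball of radius $\rho$ about $0$.
The set $\bP\cM$ is closed in $\bP\cH$, and locally it is a finite union of $d$-dimensional complex submanifolds.
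Since $K\cap\bP\cM$ is compact, there are holomorphic maps $\psi_1,\dots,\psi_J:B_2\to\bP\cM$ such that the sets $\psi_j(B_{1/2})$ cover it.
Lift $\pi\circ\psi_j$ to a holomorphic map $F_j:B_2\to\bC^{N+1}\setminus\{0\}$.
Choose $c>1$ such that
\[
c^{-1}\leq|F_j|\leq c\quad\text{and}\quad R\circ\psi_j\leq c\qquad\text{on }B_1\text{, for all }j,
\]
and choose an integer $\nu$ with $2^\nu>c^3$.

Let $P$ be homogeneous of degree $m\geq1$, and suppose that each $P\circ F_j$ vanishes to order at least $\nu m$ at $0$.
Put $M=\sup_{K\cap\bP\cM}\norm{P}$.
Theorem \ref{thm:estimate} gives $|P\circ F_j|\leq c^{2m}M$ on $B_1$.
By the Schwarz lemma, $|P\circ F_j|\leq2^{-\nu m}c^{2m}M$ on $B_{1/2}$.
The images of these smaller balls cover $K\cap\bP\cM$, so
\[
M\leq(2^{-\nu}c^3)^mM.
\]
Hence $M=0$.
Applying Theorem \ref{thm:estimate} again, $P$ vanishes on all of $\pi(\cM)$.

We imposed at most $J(\nu m)^d$ linear conditions on $P$.
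So the Hilbert function of the Zariski closure of $\pi(\cM)$ in $\bP^N$ is $O(m^d)$, and this closure has dimension at most $d$.
The nonempty fibers of $\pi$ are one-dimensional.
Therefore the Zariski closure $W$ of $\cM$ in $\cH$ has dimension at most $d+1$.

It remains to see that $W=\cM$.
Let $Y$ be an irreducible component of $W$, and let $Y^\circ$ be the set of its points at which $W$ is smooth.
This set is nonempty and Zariski open in $W$, so it meets $\cM$.
In the usual topology it is a connected manifold, dense in $Y$.
The subset $\cM\cap Y^\circ$ is closed in $Y^\circ$.
It is also open, because each of its points lies on a sheet of dimension $d+1$ contained in $W$.
Thus $Y^\circ\subseteq\cM$, and $Y\subseteq\cM$ since $\cM$ is closed.
\end{proof}

\begin{remark}
The invariant measure was not used, and linearity entered only through the fact that the sheets are complex submanifolds.
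The essential input is recurrence.
In meromorphic strata, where recurrence fails, Bakker and Mullane \cite{BM} found a manifold with real linear equations that is not algebraic.
\end{remark}

\subsection{The field of definition}

\paragraph{Setup.}
Fix $y\in\cM^\circ$ and a period chart $U$ around it.
We identify $U$ with a ball in $H=H^1(X,\Sigma;\bC)$, and the tangent spaces at all points of $U$ with $H$.
We take $U$ so small that $\cM\cap U=V\cap U$ for a single subspace $V\subseteq H$, defined over $\bR$.

\begin{proposition}
\label{prop:rigid}
There are loops $\gamma_0,\dots,\gamma_d$ in $\cM^\circ$ based at $y$, with monodromies $\Gamma_0,\dots,\Gamma_d\in\mathrm{GL}(H)$, such that $V$ is isolated among the $(d+1)$-dimensional subspaces of $H$ preserved by every $\Gamma_i$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:periodic}(i), there is a basis $y_0,\dots,y_d$ of $V$ consisting of periodic points in $U$.
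Let $\gamma_i$ go from $y$ to $y_i$ inside $V\cap U$, follow the closed orbit, and return the same way.
This loop lies in $\cM^\circ$, because $\cM^\circ$ is invariant.

The vectors $\Re y_i$ and $\Im y_i$ lie in $V$ and span it.
Let $v$ be one of them.
By Theorem \ref{thm:periodic}(ii) it is an eigenvector for a simple eigenvalue of $\Gamma_i$, so some polynomial $\Pi$ in $\Gamma_i$ is a projection onto $\bC v$.
Since $\Pi$ is nonzero on $V$, it is nonzero on every subspace $V'$ close to $V$.
If $V'$ is also preserved by $\Gamma_i$, then $v\in\Pi V'\subseteq V'$.
Applying this to each $v$ gives $V\subseteq V'$, and so $V'=V$.
\end{proof}

\begin{theorem}
\label{thm:overQbar}
The variety $\cM$ is defined over $\Qbar$.
\end{theorem}

\begin{proof}
It suffices to treat an irreducible component $Y$ of $\cM$.
Choose the point $y$ in $Y\cap\cM^\circ$.
Then $V\cap U$ and the loops $\gamma_i$ lie in the smooth locus of $Y$.

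\smallskip
\noindent\textbf{The conjugates of $Y$ are linear.}
The variety $Y$ is $\bC^\times$-invariant, and the tangent bundle of its smooth locus is preserved by $\nabla$.
By \S\ref{subsec:AG}, both properties pass to $\sigma(Y)$ for every $\sigma\in\Aut(\bC/\Qbar)$.
The second says that in period charts the smooth locus of $\sigma(Y)$ is locally an open subset of an affine subspace.
The first forces this subspace to be linear.

\smallskip
\noindent\textbf{A family of conjugates.}
The variety $Y$ is defined over some field $L\subset\bC$ that is finitely generated over $\Qbar$.
Write $L$ as the function field of a smooth irreducible $\Qbar$-variety $S$.
Spreading out $Y$ and shrinking $S$, we get an irreducible closed $\Qbar$-subvariety $\cY\subseteq\cH\times S$, flat over $S$.
The inclusion $L\subset\bC$ is a point $s_0\in S(\bC)$, and the scheme-theoretic fiber $\cY_{s_0}$ is $Y$.

Call $s\in S(\bC)$ \emph{generic} if it lies in no proper closed $\Qbar$-subvariety.
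There are countably many such subvarieties, so generic points are dense in the usual topology.
A generic point $s$ is a $\Qbar$-embedding of $L$ in $\bC$.
It extends to some $\sigma\in\Aut(\bC/\Qbar)$, and then $\cY_s=\sigma(Y)$.

\smallskip
\noindent\textbf{The family is constant.}
By flatness, $\cY\to S$ is a submersion along the smooth locus of $Y$.
So for $s$ near $s_0$ we can move the point $y$ and the loops $\gamma_i$, continuously in $s$, to a point $y_s\in U$ and loops based at $y_s$ in the smooth locus of $\cY_s$.
The tangent space $V_s\subseteq H$ of $\cY_s$ at $y_s$ tends to $V$ as $s\to s_0$.
The moved loops are homotopic in $\cH$ to the original ones, with base point staying in $U$, so their monodromies are still the $\Gamma_i$.

Now let $s$ be generic and close to $s_0$.
The tangent bundle of the smooth locus of $\cY_s$ is preserved by $\nabla$, so every $\Gamma_i$ preserves $V_s$.
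By Proposition \ref{prop:rigid}, $V_s=V$.
Near $y_s$ the variety $\cY_s$ is an open subset of a linear subspace, which must be its tangent space $V$.
Thus a nonempty open subset of $\cY_s$ lies in $V\cap U\subseteq Y$.
Both varieties are irreducible of dimension $d+1$, so $\cY_s=Y$.

These points $s$ are Zariski dense in $S_\bC$, whence $Y\times S_\bC\subseteq\cY_\bC$.
Both sides are irreducible of the same dimension, so they are equal.
In particular $Y$ is the fiber of $\cY$ over a point of $S(\Qbar)$, and is therefore defined over $\Qbar$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{remark}
Linearity alone would not suffice in Theorem \ref{thm:overQbar}.
Branched covers of a fixed elliptic curve with transcendental $j$-invariant form linear subvarieties that are not defined over $\Qbar$; see \cite[\S1.2]{KL}.
\end{remark}

\subsection{Real multiplication and torsion}

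With Theorem \ref{thm:overC} in hand, classical Hodge theory applies to $\cM^\circ$, which is smooth, quasi-projective and (by ergodicity) connected.
So the structure theorems of \cite{ssimple,Filip} can be deduced from algebraicity, as M\"oller did for closed orbits \cite{Mol_VHS,Mol_torsion}.
We include the deduction for completeness and claim no novelty for it.

\paragraph{Setup.}
Let $p:H^1_{rel}\to H^1$ be the projection to absolute cohomology.
Its kernel $W_0$ is a constant local system, since the zeros are labeled.
We quote two further results.

The first is due to Wright \cite[Theorems 1.1, 1.5]{Wright}.
The smallest field over which the local system $T\cM\subseteq H^1_{rel}$ is defined is a number field $\bk\subset\bR$.
For an embedding $\iota:\bk\to\bC$, let $T_\iota$ be the corresponding conjugate of $T\cM$ and put $H^1_\iota=p(T_\iota)$.
Then
\[
H^1=\Bigl(\bigoplus_\iota H^1_\iota\Bigr)\oplus H',
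\]
where $H'$ is semisimple and defined over $\bQ$, and the $H^1_\iota$ are simple, pairwise non-isomorphic, and do not occur in $H'$.
The projections $e_\iota$ onto the $H^1_\iota$ are thus the conjugates of the projection $e$ onto $p(T\cM)$, which is defined over $\bk$.

The second is the theorem of the fixed part \cite{Deligne,SZ}; see also \cite[Chapter 14]{PS}.
For an admissible graded-polarizable variation of $\bQ$-mixed Hodge structure on a smooth connected quasi-projective variety, the monodromy invariants form a mixed Hodge substructure of each fiber.
Such variations include $H^1$ and $H^1_{rel}$, and they are closed under duals, tensor products and kernels.

\begin{theorem}[Filip]
Let $(X,\omega)\in\cM^\circ$.
\begin{itemize}
\item[(i)] The field $\bk$ is totally real and each $e_\iota$ preserves the Hodge decomposition.
Hence $c\mapsto\sum_\iota\iota(c)e_\iota$ defines real multiplication on a factor of the Jacobian of $X$, with eigenform $\omega$.
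\item[(ii)] Let $c_j\in\bk$ and $r_j\in H_1(X,\Sigma;\bZ)$ be such that $\sum_jc_jr_j$ annihilates $W_0\cap T\cM$.
Then there is $h\in H_1(X;\bQ)$ such that
\[
\sum_j\iota(c_j)\int_{r_j}\eta=\int_h\eta
\]
for every $\iota$ and every holomorphic $1$-form $\eta$ with class in $H^1_\iota$.
\end{itemize}
\end{theorem}

Part (ii) is the statement of \cite{Filip} that the twisted Abel--Jacobi map takes torsion values, written in terms of periods.

\begin{proof}
(i) The endomorphisms of $H^1$ that commute with the monodromy form a Hodge substructure of $\End(H^1)$.
So the circle action defining the Hodge decomposition acts on this algebra by automorphisms.
Being connected, the circle fixes each of the finitely many central idempotents, and the $e_\iota$ are among them.

The intersection form is nonzero on $p(T\cM)$, which contains $[\Re\omega]$ and $[\Im\omega]$.
It is therefore nonzero on each conjugate $H^1_\iota$, and by simplicity $H^1_\iota$ is self-dual.
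The form also pairs $H^1_\iota$ nontrivially with $H^1_{\bar\iota}$, because $\int\eta\wedge\bar\eta\neq0$ for a nonzero class $\eta$ of pure type.
Thus $H^1_{\bar\iota}\cong H^1_\iota$, and $\bar\iota=\iota$.

(ii) Put $E_\iota=p^{-1}(H^1_\iota)=W_0+T_\iota$.
By (i), the map
\[
(1-e)p:H^1_{rel}(\bQ)\otimes_\bQ\bk\to H^1(\bQ)\otimes_\bQ\bk
\]
is a morphism of variations of $\bQ$-mixed Hodge structure, where $\bk$ has type $(0,0)$.
Its kernel $E$ has complexification $\bigoplus_\iota E_\iota$.
The weight $-1$ part of $E^\vee$ is dual to $\bigoplus_\iota H^1_\iota$, so it has no nonzero invariants.
By the theorem of the fixed part, the invariants of $E^\vee$ are then of type $(0,0)$, and so they annihilate holomorphic $1$-forms.
Now $E_\iota/T_\iota$ is a quotient of $W_0$, so every functional on $E_\iota$ that vanishes on $T_\iota$ is invariant.
It follows that a holomorphic form $\eta$ with absolute class in $H^1_\iota$ has relative class in $T_\iota$.

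By hypothesis, the restriction of $\sum_jc_jr_j$ to $T\cM$ factors through $p$.
So there is a unique $h_0\in H_1(X;\bk)$ that agrees with $\sum_jc_jr_j$ on $T\cM$ and annihilates $\ker e$.
The class $h=\sum_\iota\iota(h_0)$ is rational.
On $T_\iota$ it agrees with $\iota(h_0)$, hence with $\sum_j\iota(c_j)r_j$.
Evaluating on $\eta$ gives the claim.
\end{proof}

Since $e$ and $h$ are locally constant, both conclusions extend by continuity along each sheet to the self-intersection points of $\cM$.

\end{document}
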